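\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{teor}[lemm]{Theorem}
\newtheorem{deff}[lemm]{Definition}
\newtheorem{oss}[lemm]{Remark}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\cvd}{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\He}{He}

\begin{document}

\begin{center}
{\LARGE\bf Approximate Duality and KPZ Exponents\\[2mm] for One-Dimensional Lattice Gases}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove the Kardar--Parisi--Zhang exponents for one-dimensional conservative particle systems with local rates and a product or finite-range Gibbs stationary measure, under mild growth and ergodicity conditions. At every density where the flux has non-zero curvature, the current across the characteristic has variance $t^{2/3}$ and the diffusivity grows like $t^{1/3}$, up to powers of $\log t$. The asymmetry is fixed, and neither integrability nor attractiveness is assumed. Examples include asymmetric inclusion and partial exclusion, zero-range processes, exclusion with speed change and the Katz--Lebowitz--Spohn model. The proof shows that each such system is dual, up to an error bounded by Dirichlet forms, to a system of interacting diffusions whose drift is monotone and, on typical configurations, convex.
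\end{abstract}

\section{Motivations and main results}

\subsection{Introduction}

A duality relation transfers a question about one Markov process to another process on which it is easier to answer. Franceschini and Giardin\`a \cite{FG} showed that symmetric exclusion, inclusion and several related processes have dualities given by the orthogonal polynomials of their stationary measures. They proposed these bases as a tool for the study of currents and scaling limits; see \cite{ACR} for one such use.

The main prediction about currents in one dimension concerns driven systems. According to van Beijeren, Kutner and Spohn \cite{vBKS}, if the macroscopic flux $J(\rho)$ satisfies $J''(\rho)\ne0$, then density fluctuations spread over distances $t^{2/3}$ whatever the microscopic rates. The diffusivity should then grow like $t^{1/3}$, and the current along a characteristic should have variance $t^{2/3}$. These are the Kardar--Parisi--Zhang (KPZ) exponents.

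Orthogonal polynomials have been the general tool for this problem. The drive couples polynomials of different degrees, and a truncation in the degree bounds the diffusivity between $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms. The method was introduced for simple exclusion in \cite{LQSY}, applied to an energy model with Hermite duality in \cite{Ber}, and extended to exclusion with speed change in \cite{QV13}.

The true exponents are known for exactly solvable models, for instance \cite{FS}, and for attractive models with a microscopic concavity property \cite{CG,BCS,BS,BKS}. They are also known for the KPZ equation \cite{BQS} and for diffusions with potentials of O'Connell--Yor type \cite{LNS}. For finite-range exclusion, the Laplace transform of the diffusivity was determined in \cite{QV07} by comparison with a nearest-neighbour process having the same flux. Results for broad classes of rates concern an asymmetry that vanishes in the limit; see \cite{GJ}, and \cite{Gab} for the inclusion process. To our knowledge the exponents at fixed asymmetry were open for the inclusion process, for general zero-range processes and for general exclusion with speed change.

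This paper obtains the exponents for all of these systems. We give up exact duality and allow an error in the duality relation. In exchange, a dual process always exists, and it can be chosen to have the monotonicity and convexity that the original process lacks.

\subsection{Results}

Occupation numbers take values in $I=\{0,\dots,n_{\max}\}$, with $n_{\max}\ge1$, or in $I=\{0,1,\dots\}$.

\begin{deff}[Lattice gas]
A lattice gas of range $r$ has generator
\[
L=\sum_x L_x,\qquad L_xf(\eta)=\sum_{\eta'}c_x(\eta,\eta')\,[f(\eta')-f(\eta)] .
\]
The rates are translation covariant, and $c_x$ depends only on the sites of $[x-r,x+2r]$. It vanishes unless $\eta$ and $\eta'$ agree outside $[x,x+r]$ and have the same number of particles in that interval.
\end{deff}

We make three assumptions.
\begin{enumerate}
\item[(A1)] \emph{Stationary measure.} The translation invariant measure $\nu$ on $I^\Z$ is of one of two types. Either it is a product measure whose marginal is positive on $I$ and has an exponential moment. Or $I$ is finite and $\nu$ is a Markov chain of order $r$ with positive transition probabilities, that is, a finite-range Gibbs measure. Its periodic version $\nu_N$, proportional to the product of the transition probabilities around the ring $\Z/N\Z$, is stationary for all large $N$.
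\item[(A2)] \emph{Growth.} The rates $c_x(\eta,\eta')$ and the reversed rates $c_x(\eta',\eta)\nu_N(\eta')/\nu_N(\eta)$ are bounded by a polynomial in the nearby occupation numbers.
\item[(A3)] \emph{Local ergodicity.} Condition $\nu$ on the configuration outside an interval of length $\ell\ge\ell_0$ and on the number $n$ of particles inside. The Dirichlet form of the transitions that change only sites of the interval has spectral gap at least $(\ell+n)^{-C}$.
\end{enumerate}

Let $\Lambda(\theta)=\lim_N N^{-1}\log\E_{\nu_N}e^{\theta\sum_x\eta_x}$, and let $\nu_\theta$ be the corresponding tilt of $\nu$. The density is $\rho=\Lambda'(0)$ and the compressibility is $\chi=\Lambda''(0)>0$. The flux is defined near $\rho$ by
\[
J(\Lambda'(\theta))=\E_{\nu_\theta}\Big[L_0\sum_xx\eta_x\Big].
\]
The two-point function is $S(x,t)=\lim_N S_N(x,t)$, where $S_N(x,t)=\Cov(\eta_0(0),\eta_x(t))$ is computed for the stationary process on the ring. The limit exists by Lemma \ref{speed}.

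\begin{teor}\label{main}
Assume {\rm(A1)--(A3)} and $J''(\rho)\ne0$. There is a constant $C$ such that the following holds for all large $t$ and every integer $y$ with $|y-J'(\rho)t|\le1$.
\begin{enumerate}
\item[i)] {\bf Current fluctuations.}
\[
\frac{t^{2/3}}{(\log t)^{C}}\le\sum_x|x-y|\,S(x,t)\le t^{2/3}(\log t)^{C}.
\]
\item[ii)] {\bf Diffusivity.}
\[
\frac{t^{1/3}}{(\log t)^{C}}\le\frac1t\sum_x(x-y)^2\,S(x,t)\le t^{1/3}(\log t)^{C}.
\]
\end{enumerate}
\end{teor}

Up to an additive constant, the sum in i) is the variance of the net number of particles crossing the space-time segment from $(0,0)$ to $(y,t)$; see Section \ref{twopoint}.

\begin{oss}
\rm The table lists some nearest-neighbour examples. In the first three rows, jumps to the right and to the left carry constant factors $p\neq q$.
\begin{center}\small
\begin{tabular}{c|c|c|c}
\it Process&\it Rate from $x$ to $x'$&\it Stationary measure&\it Densities covered\\ \hline
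Partial exclusion&$\eta_x(2j-\eta_{x'})$&Binomial&all\\
Inclusion&$\eta_x(2k+\eta_{x'})$&Negative Binomial&all\\
Zero-range&$g(\eta_x)$, as in \cite{LSV}&product&$J''(\rho)\ne0$\\
Speed change \cite{QV13}&local&Bernoulli&$J''(\rho)\ne0$\\
Katz--Lebowitz--Spohn \cite{KLS}&local&Ising&$J''(\rho)\ne0$
\end{tabular}
\end{center}
The first two rows are the driven versions of SEP($j$) and SIP($k$) of \cite{FG}, with fluxes $(p-q)\rho(2j-\rho)$ and $(p-q)\rho(2k+\rho)$. In the last two rows we require each nearest-neighbour exchange to have positive rate in at least one direction. In all five cases the gap in (A3) is at least of order $\ell^{-2}$, uniformly in $n$. This is proved in \cite{KS} for inclusion, in \cite{LSV} for zero-range and in \cite{LY} for the last two rows. Partial exclusion is a projection of simple exclusion on a ladder.
\end{oss}

\subsection{Comments}

\paragraph{General strategy of the proof.}
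We cut the system into blocks whose length $m$ is a power of $\log t$, and attach one real height to each block by a product kernel. The blocks travel at the characteristic speed. The kernel intertwines the lattice gas with a system of diffusions, up to $m^C$ times the geometric mean of the two Dirichlet forms. This error is not small. However, the time integral of each Dirichlet form is bounded by the corresponding variance, so the two variances agree within a factor $m^C$.

\paragraph{The role of Hermite polynomials.}
The drift of the dual process is read from a Hermite expansion in the block density. The term of degree one only shifts all heights, and the term of degree two is cancelled by the motion of the blocks. The term of degree three has coefficient proportional to $J''(\rho)$. It produces the definite quadratic form $w^2+ww'+w'^2$ of the Sasamoto--Spohn discretization \cite{SS} of the KPZ equation. Thus curvature of the macroscopic flux becomes microscopic convexity of the dual.

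\paragraph{Old and new arguments.}
Bounding a generator without flux by its Dirichlet form is the sector condition of \cite{Var}. It was used to compare exclusion processes through resolvents in \cite{Set,QV07} and through semigroups in \cite{QS}. Our analysis of the dual follows the scheme of \cite{CG,BCS,BS,BQS}, which couples stationary processes at nearby densities. Convexity was used in that scheme for non-integrable diffusions in \cite{LNS}. The new ingredients are the construction of the dual and the comparison between different state spaces in Theorem \ref{duality}.

\paragraph{What is not proved.}
We do not remove the logarithms or identify a limit law. Systems whose stationary measure is not of the type in (A1) are not covered, nor are the continuous-energy processes of \cite{FG}.

\subsection{Paper organization}
Section \ref{prelim} collects facts on the two-point function, on stationarity and on block sums. Section \ref{dual} constructs the dual diffusion and computes its exponents. Section \ref{approx} proves the approximate duality and deduces Theorem \ref{main}.

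\section{Preliminaries: stationarity and Hermite expansions}\label{prelim}

From now on $t$ is large, $y$ is as in Theorem \ref{main}, and
\[
v=y/t,\qquad R=\log t,\qquad m=2\lceil R^{16}\rceil,\qquad \sigma=\sqrt{m\chi},\qquad M=2\lceil t^6\rceil .
\]
The ring has $N=mM$ sites, except in Lemma \ref{speed}. Positive constants $C,\varepsilon$ depend only on the model and may change from line to line. A quantity is \emph{negligible} if it is $O(t^{-k})$ for every $k$. Examples are $e^{-\varepsilon R^2}$ and $e^{-\varepsilon m}$. All such bounds below are uniform in the site and time indices, so they can be summed over the ring and integrated over $[0,t]$.

\subsection{The two-point function}\label{twopoint}

\begin{lemm}\label{speed}
The limit $S$ exists. For large $t$, $N\ge t^3$ and $|x|\le N/2$ one has $|S_N(x,t)-S(x,t)|\le e^{-N^\varepsilon}$. If also $|x|\ge t^2$, then $|S_N(x,t)|\le e^{-|x|^\varepsilon}$.
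\end{lemm}
\pf
Let $n\ge t^2/4$ be large. Take two stationary copies, possibly on different rings, which agree initially within distance $n$ of a site and use the same Poisson clocks there. By stationarity, (A2) and the exponential moment, the probability that an occupation number in this region exceeds $k$ before time $t$ is at most $Cn(1+t)e^{-\varepsilon k}$. Take for $k$ a power of $n$ so small that otherwise the total rate per site is at most $n^{1/4}$. A discrepancy can then reach the centre only through a chain of $\varepsilon n$ successive clock rings, which has probability at most $e^{-\varepsilon n}$. The claims follow, since $\nu_N$ is exponentially mixing and its marginals converge exponentially fast.
\cvd

For a function $e$ on the ring define
\[
H^y(\eta)=\sum_xe(x-y)(\eta_x-\rho),\qquad \cV(e)=\E\big[(H^y(\eta(t))-H^0(\eta(0)))^2\big],
\]
and let $d_e(x)=\sum_{x'}(e(x'+x)-e(x'))^2$. Since $\sum_xS_N(x,t)$ does not depend on $t$, expanding the square gives
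\begin{equation}\label{varid}
\cV(e)=\sum_xd_e(x-y)S_N(x,t)-\sum_xd_e(x)S_N(x,0).
\end{equation}
We use two test functions,
\[
e_1=\frac1{\sqrt2}\,{\bf 1}_{(0,N/2]},\qquad e_2(x)=\frac{\sqrt N}{\sqrt2\,\pi}\cos\frac{2\pi x}N .
\]
For $|x|\le N/2$ they give $d_{e_1}(x)=|x|$ and $d_{e_2}(x)=(N/\pi)^2\sin^2(\pi x/N)$. By Lemma \ref{speed},
\begin{equation}\label{moments}
\cV(e_p)=\sum_x|x-y|^pS(x,t)+O(1),\qquad p=1,2 .
\end{equation}
For $e=e_1$, the variable $\sqrt2\,(H^y(\eta(t))-H^0(\eta(0)))$ is the difference of the currents through the two ends of the half ring. These become independent as $N\to\infty$, which justifies the interpretation of part i).

\subsection{The entropy flux}

Stars denote adjoints with respect to the stationary measure, and $a_x$ denotes the translate of a local function $a$.

\begin{lemm}\label{flux}
There is a local function $a$ of polynomial growth such that $L_x^*1=a_{x+1}-a_x$. Its mean $\bar a(\theta)=\E_{\nu_\theta}a$ satisfies $\bar a'(\theta)=J(\Lambda'(\theta))$.
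\end{lemm}
\pf
The functions $\delta_x=L_x^*1$ are local and of polynomial growth. By stationarity their sum vanishes identically on every large ring. In particular, they have mean zero under the product of the one-site marginals of $\nu$. Let $E_k$ integrate out the sites to the left of $k$ with respect to this product, and set
\[
a_k=\sum_x\big(E_k\delta_x-{\bf 1}_{x\ge k}\,\delta_x\big).
\]
Only finitely many terms are non-zero, and $a_{k+1}-a_k=\delta_k+\sum_x(E_{k+1}-E_k)\delta_x$. The last sum vanishes, because the sum of those $\delta_x$ that involve $\eta_k$ does not depend on $\eta_k$.

Since $L_0$ conserves particles, its adjoint is the same for all $\nu_\theta$. Therefore
\[
J(\Lambda'(\theta))=\sum_xx\Cov_{\nu_\theta}(\eta_x,a_1-a_0)=\sum_x\Cov_{\nu_\theta}(\eta_x,a_0)=\bar a'(\theta).
\]
\cvd

\subsection{Block sums and Hermite polynomials}

In the Markov case, the \emph{state} $\omega$ at a site is the list of the last $r$ occupation numbers. In the product case there is a single dummy state. The transfer matrix is
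\[
T_\theta(\omega,\omega')=\E_\nu[e^{\theta\eta_1};\,\omega_1=\omega'\mid\omega_0=\omega].
\]
For complex $\theta$ near $0$ it has a simple leading eigenvalue $e^{\Lambda(\theta)}$. The right and left eigenvectors $\varphi(\omega)$ and $\varphi^*(\omega)$ can be taken analytic in $\theta$, positive for real $\theta$, and normalized by
\begin{equation}\label{norm}
\sum_\omega\varphi^*(\omega)\varphi(\omega)=1 .
\end{equation}
For $0<|k|\le\pi$ the spectral radius of $T_{ik}$ is less than one, since the constant configurations $0$ and $1$ are both allowed.

Fix an even smooth function $\zeta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Fix also a small $k_0>0$. For real $\ell\in[m/4,2m]$ and $B$ analytic and bounded on $|\theta|\le3k_0$, define
\[
P_\ell[B](x)=\frac1{2\pi}\int\zeta(k/k_0)\,B(ik)\,e^{\ell\Lambda(ik)-ikx}\,dk .
\]
We write $F\doteq G$ if $\sup_x(1+|x|)^n|F(x)-G(x)|$ is negligible for every $n$. Let $\gamma_\ell$ be the Gaussian density with mean $\ell\rho$ and variance $\sigma_\ell^2=\ell\chi$. Put $w=(x-\ell\rho)/\sigma_\ell$, and let $\He_n$ be the monic Hermite polynomials of the standard Gaussian law.

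\begin{lemm}\label{llt}
\begin{enumerate}
\item[i)] $P_\ell[B]*P_{\ell'}[B']\doteq P_{\ell+\ell'}[BB']$. The same holds if the convolution integral is replaced by a sum over any translate of $\Z$.
\item[ii)] Let $\ell$ be an integer. Starting from the state $\omega$, the $\nu$-probability that the next $\ell$ sites contain $n$ particles and end in the state $\omega'$ is $\doteq P_\ell[\varphi(\omega)\varphi^*(\omega')](n)$, as a function of $n\in\Z$. The expectation on this event of a translate of $a$ placed in the middle of the block is $\doteq P_\ell[\bar a\,\varphi(\omega)\varphi^*(\omega')](n)$.
\item[iii)] If $B(\theta)=B_n\theta^n+O(\theta^{n+1})$, then for complex $|w|\le3R$
\[
P_\ell[B](x)=\gamma_\ell(x)\,\sigma_\ell^{-n}\big(B_n\He_n(w)+O(R^{n+3}/\sigma)\big).
\]
On the real region $|w|\ge R$ one has $P_\ell[B]\doteq0$.
\end{enumerate}
\end{lemm}
\pf
In i) the two Fourier transforms differ only for $|k|\ge k_0$. There they are $O(e^{-\varepsilon m})$, together with each derivative. The sum equals the integral by Poisson summation, because $4k_0<2\pi$.

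In ii) the Fourier series are entries of $T_{ik}^\ell$, with one factor of bounded length inserted in the middle in the second case. Up to errors $O(e^{-\varepsilon m})$ in each derivative, the powers of $T_{ik}$ can be replaced by their leading spectral parts for $|k|\le2k_0$, and by zero for $|k|\ge k_0$.

For iii), discard $|k|\ge k_0$ and move the remaining contour to $\theta=(w+is)/\sigma_\ell$, with $s$ real. Both steps cost $O(e^{-\varepsilon m})$. On the new contour
\[
\ell\Lambda(\theta)-\theta x=-\frac{w^2}2-\frac{s^2}2+O\Big(\frac{(R+|s|)^3}{\sigma}\Big),
\]
and the error is at most $s^2/4+C$ if $k_0$ is small. The expansion follows from the identity $\He_n(w)=(2\pi)^{-1/2}\int(w+is)^ne^{-s^2/2}ds$. For real $\pm w\ge R$, moving the contour to $\operatorname{Re}\theta=\pm R/\sigma_\ell$ gives $|P_\ell[B]|\le Ce^{-R^2/2}$. Integration by parts gives $|P_\ell[B](x)|\le C_n(m/|x|)^{2n}$ for every $n$. The geometric mean of these bounds proves the last claim.
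\cvd

The functions $P_\ell[B]$ may be negative in the tails, so we modify them there. For $B$ positive on the real axis set
\begin{equation}\label{pdef}
p_\ell[B]=B(0)\,\gamma_\ell\,\exp\Big(\zeta(w/R)\log\frac{P_\ell[B]}{B(0)\gamma_\ell}\Big).
\end{equation}
By Lemma \ref{llt} iii), this function is smooth and within a bounded factor of $\gamma_\ell$. Its logarithmic derivatives in $x$ and $\ell$ are bounded by $m^C(1+x^2)$, and
\begin{equation}\label{pP}
p_\ell[B]\doteq P_\ell[B],\qquad \partial_\ell\, p_\ell[B]\doteq P_\ell[\Lambda B],\qquad -\partial_x\,p_\ell[B]\doteq P_\ell[\theta B].
\end{equation}

\section{The dual diffusion}\label{dual}

\subsection{Construction}

In a frame moving at speed $v$, the relevant entropy flux is
\[
A(\theta)=\bar a(\theta)-v\Lambda(\theta)=A_0+A_1\theta+\hat A(\theta),\qquad \hat A(\theta)=O(\theta^2).
\]
By Lemma \ref{flux}, $A'=J(\Lambda')-v\Lambda'$. Hence
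\begin{equation}\label{Ahat}
\hat A(\theta)=O(1/t)\,\theta^2-\big(\varkappa+O(1/t)\big)\theta^3+O(\theta^4),\qquad \varkappa=-\tfrac16\chi^2J''(\rho)\ne0 .
\end{equation}
Let $q$ be $p_m[1]$, normalized to be a probability density. With $w=(u-m\rho)/\sigma$ define
\[
\hat a(w)=\sigma^3\zeta(w/R)\frac{P_m[\hat A](u)}{P_m[1](u)},\qquad
a^\sharp(u)=A_0-A_1\frac{q'(u)}{q(u)}+\sigma^{-3}\hat a(w).
\]
Then
\begin{equation}\label{match}
q\doteq P_m[1],\qquad a^\sharp q\doteq P_m[A].
\end{equation}
Write $q(u)=\mathrm{const}\cdot e^{-V(w)}$, with $V(w)=w^2/2$ for $|w|\ge2R$. Lemma \ref{llt} iii) and Cauchy's estimates give
\begin{equation}\label{Va}
\|V-w^2/2\|_{C^3}\le CR^3/\sigma,\qquad \|\hat a+\varkappa\,\zeta(\cdot/R)\He_3\|_{C^2}\le CR^6/\sigma .
\end{equation}
Recall that $\sigma$ is of order $R^8$. Set $K=R^4$ and
\begin{align}
G(w,w')&=-e^{V(w)+V(w')}\int_0^\infty\big[\hat a(w+s)-\hat a(w'-s)\big]e^{-V(w+s)-V(w'-s)}\,ds,\label{Gdef}\\
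b(w,w')&=K\big(V'(w')-V'(w)\big)+G(w,w').\nonumber
\end{align}
By construction,
\begin{equation}\label{Geq}
(\partial_w-\partial_{w'})\big(Ge^{-V(w)-V(w')}\big)=\big(\hat a(w)-\hat a(w')\big)e^{-V(w)-V(w')}.
\end{equation}

A dual configuration is a real sequence $(z_j)_{j\in\Z}$, taken modulo the addition of an integer, such that $U=z_{j+M}-z_j$ is an integer independent of $j$. We put
\[
u_j=z_{j+1}-z_j,\qquad Z_j=(z_j-jm\rho)/\sigma,\qquad w_j=Z_{j+1}-Z_j .
\]
Let $\nu'$ be the probability measure proportional to $\prod_{j=1}^Mq(u_j)$, with respect to Lebesgue measure in $z_1,\dots,z_M$ and counting measure in $U$. The dual generator is $L'=\sum_{j=1}^ML_j'$, where
\[
L'_j=\sigma^{-3}\big(K\partial_{Z_j}^2+b(w_{j-1},w_j)\,\partial_{Z_j}\big)-A_1\partial_{z_j}.
\]
By \eqref{Geq},
\begin{equation}\label{dualflux}
(L_j')^*1=a^\sharp(u_j)-a^\sharp(u_{j-1}).
\end{equation}
Thus $\nu'$ is stationary, with Dirichlet form $\cE'(g)=\sigma^{-3}K\sum_j\E_{\nu'}(\partial_{Z_j}g)^2$. The adjoint $L'^*$ is obtained by changing the signs of $G$ and $A_1$. The term with $A_1$ has no effect on the increments.

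Let $\bar w(\theta)$ and $\bar b(\theta)$ be the means of $w$ and $b(w,w')$ when $w,w'$ are independent with density proportional to $e^{-V(w)+\theta w}$. For the rest of this section we assume $\varkappa>0$. The other case is reduced to this one by $Z\mapsto-Z$.

\begin{lemm}\label{drift}
\begin{enumerate}
\item[i)] Everywhere, $V''\in[1/2,2]$, and $-\partial_wb$ and $\partial_{w'}b$ lie in $[K/4,4K]$.
\item[ii)] On the square $|w|,|w'|\le R/2$, the Hessian of $b$ is at least $\varkappa/2$.
\item[iii)] In $C^2[-1,1]$, $\bar w(\theta)=\theta+o(1)$ and $\bar b(\theta)=3\varkappa\theta^2+o(1)$. Moreover $|\bar b'(0)|\le C\sigma/t$.
\end{enumerate}
\end{lemm}
\pf
The integrand in \eqref{Gdef} is odd about $s=(w'-w)/2$, so $G$ is symmetric and it suffices to consider $w\ge w'$. The weight multiplying the square bracket is $e^{-s^2-s(w-w')}$ times a factor which is $1+O(R^3/\sigma)$ in $C^2$. Differentiating under the integral gives $\|G\|_{C^2}\le CR^3$, and i) follows.

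For $V=w^2/2$ and $\hat a=-\varkappa\He_3$, formula \eqref{Gdef} gives $\varkappa(w^2+ww'+w'^2-2)$. On the square, the values $s>R/2$ contribute negligibly. So, by \eqref{Va}, $G$ differs there from this polynomial by $O(R^6/\sigma)$ in $C^2$. The Hessian of the polynomial has eigenvalues $\varkappa$ and $3\varkappa$, and $K|V'''|\le C/R$. This proves ii) and the first part of iii).

Finally, multiplying \eqref{Geq} by $we^{\theta(w+w')}$ and integrating gives $\bar b(\theta)=-\frac d{d\theta}\E_\theta\hat a$. The moments of $P_m[B]$ are the derivatives at $0$ of $Be^{m\Lambda}$. Hence the first two derivatives of $\E_\theta\hat a$ at $0$ differ negligibly from those of $\sigma^3\hat A(\theta/\sigma)$. Now use \eqref{Ahat}.
\cvd

\subsection{Exponents of the dual}

Define, for the stationary dual process,
\[
H'(z)=\sum_{j=1}^Me(jm)(u_j-m\rho),\qquad \cV'(e)=\E_{\nu'}\big[(H'(z(t))-H'(z(0)))^2\big].
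\]

\begin{teor}\label{dualexp}
For $p=1,2$ one has $m^{-C}t^{2p/3}\le\cV'(e_p)\le m^Ct^{2p/3}$.
\end{teor}
\pf
After a change of time, the increments are those of
\[
dZ_j=b(w_{j-1},w_j)\,ds+\sqrt{2K}\,dW_j,\qquad 0\le s\le\tau=t/\sigma^3,
\]
with Brownian motions $W_j$ that are $M$-periodic in $j$. Until the last step we drop the condition $U\in\Z$. For $|\theta|\le1$, let $Z^\theta$ start with $Z_0^\theta(0)=0$ and with independent increments $w_1,\dots,w_M$ of density proportional to $e^{-V+\theta w}$. The increments are stationary by \eqref{Geq}. We use the same Brownian motions and the same initial quantiles for all $\theta$.

Put $X_i^\theta=Z_i^\theta(\tau)$, so that $\E X_i^\theta=i\bar w(\theta)+\tau\bar b(\theta)$. Let $i(\theta)$ be the integer nearest to $-\tau\bar b'(\theta)/\bar w'(\theta)$. By Lemma \ref{drift} iii), $i(0)=0$ and
\begin{equation}\label{mean}
|i(\theta+\delta)-i(\theta)|\le1+C\tau|\delta|,\qquad
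\E\big[X^{\theta+\delta}_{i(\theta)}-X^\theta_{i(\theta)}\big]\le C|\delta|+C\tau\delta^2 .
\end{equation}

Let $k_\theta(x)$ be $\Cov_\theta({\bf 1}_{w>x},w)$ divided by the density at $x$. That density equals $\Cov_\theta({\bf 1}_{w>x},V'(w))$. Since $2V'(w)-w$ and $2w-V'(w)$ are increasing, $1/2\le k_\theta\le2$. One has $\Cov_\theta(w,F(w))=\E_\theta[k_\theta F']$, and quantiles move with velocity $k_\theta$ as $\theta$ varies. In particular
\begin{equation}\label{quant}
\delta/2\le w_j^{\theta+\delta}(0)-w_j^\theta(0)\le2\delta\qquad(\delta>0).
\end{equation}

\smallskip\noindent\emph{Step 1: a random walk.}
The equation linearized around $Z^\theta$ is $\partial_sY=\mathcal AY$, where
\[
(\mathcal AY)_j=\partial_{w'}b\,(Y_{j+1}-Y_j)-\partial_wb\,(Y_{j-1}-Y_j).
\]
By Lemma \ref{drift} i), $Y_i(\tau)=\sum_jp^\theta(i,j)Y_j(0)$, where $p^\theta$ is the transition kernel of a random walk on $\Z$ with rates at most $4K$. Let $D^\theta$ be a random variable with $\PP(D^\theta=d)=\E\,p^\theta(i,i-d)$, a law that does not depend on $i$. The values $|D^\theta|>CK\tau$ contribute negligibly to its moments.

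The difference of two solutions obeys a linear equation of the same kind wherever their Brownian motions agree. Hence, up to negligible errors, the evolution at a site depends only on the data within distance $t^2$.

The increments of $Y$ solve a forward equation with non-negative rates, which preserves positivity and total mass. So $\partial w_d(\tau)/\partial w_0(0)\ge0$. Taking for $Y(0)$ a step at the origin, repeated periodically, we see that this derivative has mean $\PP(D^\theta\equiv d\bmod M)$. The covariance formula with $k_\theta$ now gives
\begin{equation}\label{SP}
\tfrac12\,\PP(D^\theta\equiv d)\le\Cov\big(w_0^\theta(0),w_d^\theta(\tau)\big)\le2\,\PP(D^\theta\equiv d).
\end{equation}
Apply \eqref{varid} to the increments and the indicator of a half ring. The contributions of the two ends have negligible covariance. Thus, for $|i|\le C\tau$,
\begin{equation}\label{varD}
\tfrac12\,\E|D^\theta-i|-1\le\Var X_i^\theta\le2\,\E|D^\theta-i|+1 .
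\end{equation}

\smallskip\noindent\emph{Step 2: a Cole--Hopf inequality.}
Outside an event of negligible probability, all increments of $Z^\theta$ stay in $[-R/2,R/2]$ up to time $\tau$. This follows from stationarity and the Gaussian tails on a time grid of mesh $1/t$, together with the bound $m^C$ on the drift before the exit time.

Let $\tilde Z$ be another solution with the same noise and with increments in this range, and let $Y=\tilde Z-Z^\theta$. By Lemma \ref{drift} ii),
\[
\partial_sY_j\ge(\mathcal AY)_j+\frac\varkappa4\big[(Y_{j+1}-Y_j)^2+(Y_{j-1}-Y_j)^2\big].
\]
Take $\beta=\varkappa/(16K)$, so that $\beta|Y_{j\pm1}-Y_j|\le1$. Since $e^x-1\le x+x^2$ for $|x|\le1$, we get $\partial_se^{\beta Y}\ge\mathcal Ae^{\beta Y}$. Therefore
\begin{equation}\label{CH}
e^{\beta Y_i(\tau)}\ge\sum_jp^\theta(i,j)\,e^{\beta Y_j(0)} .
\end{equation}

\smallskip\noindent\emph{Step 3: upper bounds.}
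Let $\Psi(\theta)=\E|D^\theta-i(\theta)|$. For $\tau^{2/3}\le n\le\tau^{0.9}$ take $\delta=\varepsilon n/\tau$ and $i=i(\theta)$. Apply \eqref{CH} to $\tilde Z=Z^{\theta\pm\delta}$. By \eqref{quant}, outside an event of negligible probability,
\[
\sum_{\pm j\ge n}p^\theta(i,j)\le\exp\big(\beta(X_i^{\theta\pm\delta}-X_i^\theta-\delta n/2)\big).
\]
The right side is negligible unless $X_i^{\theta\pm\delta}-X_i^\theta>\delta n/4$. By \eqref{mean}, this difference has mean at most $\delta n/8$ if $\varepsilon$ is small. Chebyshev's inequality, \eqref{varD} and \eqref{mean} give
\begin{equation}\label{tail}
\PP\big(|D^\theta-i(\theta)|\ge n\big)\le\frac{C\tau^2}{n^4}\Big(n+\sup_{|\theta'-\theta|\le\tau^{-0.1}}\Psi(\theta')\Big).
\end{equation}

Let $\Psi_k$ be the supremum of $\Psi$ over $|\theta|\le1-k\tau^{-0.1}$. Integrate \eqref{tail} from $C_1\tau^{2/3}$ to $\tau^{0.9}$, and use its value at $\tau^{0.9}$ for the remaining range $n\le CK\tau$. For a large constant $C_1$ this gives
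\[
\Psi_{k+1}\le C\tau^{2/3}+\tfrac12\Psi_k .
\]
Since $\Psi_0\le CK\tau$, after $C\log\tau$ iterations we obtain $\Psi(\theta)\le C\tau^{2/3}$ for $|\theta|\le1/2$. For $|\theta|\le1/4$ the right side of \eqref{tail} is then at most $C\tau^2/n^3$. Integrating again gives, for such $\theta$ and $n\ge\tau^{2/3}$,
\begin{equation}\label{upper}
\E(D^0)^2\le C\tau^{4/3},\qquad \E\big(|D^\theta-i(\theta)|-n\big)_+\le\frac{C\tau^2}{n^2}+CK\tau^{0.3}.
\end{equation}

\smallskip\noindent\emph{Step 4: the lower bound.}
Let $n=\lceil C_2\tau^{2/3}\rceil$ with $C_2$ large, and let $\theta=n^{-1/2}$. Then $|i(\pm\theta)|\le n/2$. Let $\tilde Z^\pm$ start from height zero at the origin, with the increments of $Z^{\pm\theta}$ for $-n\le j<n$ and with those of $Z^0$ on the rest of the ring. Since $n\theta^2=1$, its initial law has a density with bounded second moment relative to that of $Z^0$. Thus Step 2 applies to $\tilde Z^\pm$, and the Cauchy--Schwarz inequality gives
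\[
\E\tilde Z^\pm_0(\tau)-\E X_0^0\le C(\Var X_0^0)^{1/2}.
\]
Initially $|\tilde Z_j^\pm-Z_j^{\pm\theta}|\le2\theta(|j|-n)_+$. By \eqref{CH}, Jensen's inequality and \eqref{upper},
\[
\E\tilde Z_0^\pm(\tau)\ge\tau\bar b(\pm\theta)-C\theta\tau^2/n^2 .
\]
Add these inequalities for the two signs and use Lemma \ref{drift} iii). For $C_2$ large,
\[
C(\Var X_0^0)^{1/2}\ge\frac\tau n\Big(3\varkappa-\frac{C\tau}{n^{3/2}}\Big)\ge\varepsilon\tau^{1/3}.
\]
By \eqref{varD}, $\E|D^0|\ge\varepsilon\tau^{2/3}$. With \eqref{upper}, this shows that $\E|D^0|^p$ is of order $\tau^{2p/3}$ for $p=1,2$.

\smallskip\noindent\emph{Step 5: conclusion.}
Under the product measure, \eqref{varid} and \eqref{SP} show that the variance defining $\cV'(e_p)$ is of order $\sigma^2m^{p-1}\E|D^0|^p$. It remains to restore the condition $U\in\Z$. By \eqref{match} and Poisson summation, $\sum_{U\in\Z}q(U-x)-1$ is negligible, uniformly in $x$. So any $M-1$ increments have the same density under $\nu'$ and under the product measure, up to a negligible relative error. Expand the square in $\cV'(e_p)$. By Step 1, each term depends, up to a negligible error, on at most $Ct^2<M$ initial increments. The two variances therefore differ negligibly.
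\cvd

\section{Approximate duality: proof of Theorem \ref{main}}\label{approx}

\subsection{The duality kernel}

Let $\xi\in\mathbb R$ be the position of the frame. We think of $z_j$ as the height of the particle configuration at the real point $\xi_j=\xi+jm$. A set of \emph{anchors} is a sequence of integers $x_j$ with
\[
x_{j+M}=x_j+N,\qquad |x_j-\xi_j-m/2|\le m/8 .
\]
Let $n_j$ be the number of particles in the block $\mathcal B_j=(x_{j-1},x_j]$, and let $\omega_j$ be the state at $x_j$. Let $h_j\in\Z$ be heights with $h_j-h_{j-1}=n_j$. The pair $(h,z)$ is taken modulo a common integer shift. The point $\xi_j$ splits $\mathcal B_j$ into parts of lengths $\ell_j=\xi_j-x_{j-1}$ and $\ell_j'=x_j-\xi_j$. We give these parts the weights
\[
p_j=p_{\ell_j}[\varphi(\omega_{j-1})](z_j-h_{j-1}),\qquad p_j'=p_{\ell_j'}[\varphi^*(\omega_j)](h_j-z_j).
\]

We use three probability measures on pairs $(\eta,z)$.
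\begin{itemize}
\item Under $\mu$, the configuration $\eta$ has law $\nu_N$. Given $\eta$, the $z_j$ are independent with densities proportional to $p_jp_j'$.
\item Under $\mu'$, the sequence $z$ has law $\nu'$. Given $z$, the pairs $(h_j,\omega_j)$ are independent with weights proportional to $p_j'p_{j+1}$.
\item Under $\tilde\mu$, the triple $(h,\omega,z)$ has density proportional to $\prod_jp_jp_j'$.
\end{itemize}
In the last two cases, the content of $\mathcal B_j$ is then drawn from $\nu$ conditioned on $(\omega_{j-1},n_j,\omega_j)$. If this triple is impossible, the block receives a dummy content, and functions of $\eta$ that need this content are set to zero.

\begin{lemm}\label{TV}
The total variation distances between $\mu$, $\mu'$ and $\tilde\mu$ are negligible.
\end{lemm}
\pf
By Lemma \ref{llt} i), ii) and \eqref{pP}, the integral $\int p_jp_j'\,dz_j$ is $\doteq$ the $\nu$-probability of $(n_j,\omega_j)$ given $\omega_{j-1}$. By Lemma \ref{llt} i) and \eqref{norm},
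\begin{equation}\label{sumanchor}
\sum_{h_j,\omega_j}p_j'p_{j+1}\doteq q(u_j),
\end{equation}
uniformly in $z_j$. All these kernels have mass one up to a negligible error. Replace the $M$ factors one at a time. This shows that the $(h,\omega)$-marginals of $\mu$ and $\tilde\mu$ are at negligible distance, and likewise the $z$-marginals of $\mu'$ and $\tilde\mu$. In each case the conditional laws of the other variables coincide.
\cvd

Call a function \emph{tame} if it is bounded by $t^C(1+\sum_j|n_j|+\sum_j|u_j|)$. Call a variable \emph{moderate} if it is bounded by $m^C$ times a fixed polynomial in a bounded number of the quantities $|z_j-h_{j-1}|$ and $|h_j-z_j|$. Under all three measures, a moderate variable has moments bounded by powers of $m$, and it is at most $m^C$ outside an event of negligible probability. By Lemma \ref{TV} and H\"older's inequality, a product of boundedly many tame and moderate factors has the same mean under the three measures, up to a negligible error. We write $\E$ for any of these means.

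Let $o_j$ be a middle site of $\mathcal B_j$. The following variables are moderate:
\[
\alpha_j=a_{o_j},\qquad \alpha_j^\sharp=a^\sharp(u_{j-1}),\qquad \lambda_j=\partial_{\ell_j}\log p_j,\qquad \lambda_j'=\partial_{\ell_j'}\log p_j'.
\]
By the \emph{variables of anchor $j$} we mean $h_j$, $\omega_j$ and the contents of $\mathcal B_j$ and $\mathcal B_{j+1}$. A moderate variable is \emph{centred in} a group of variables if its $\tilde\mu$-conditional mean, given all the other variables, is negligible in $L^1$. Its product with tame functions of those other variables then has negligible mean.

\begin{lemm}\label{centred}
\begin{enumerate}
\item[i)] $\lambda_j-\lambda_j'$ is centred in $z_j$.
\item[ii)] $\lambda_{j+1}-\lambda_j'$ is centred in the variables of anchor $j$.
\item[iii)] $\alpha_j-v\lambda_j-\alpha_j^\sharp$ is centred in $z_j$ together with the variables of anchor $j-1$.
\end{enumerate}
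\end{lemm}
\pf
In each case it suffices to show that the unnormalized conditional mean is $\doteq0$. By \eqref{pP}, inserting $\lambda_j$ or $\lambda_j'$ multiplies the symbol $B$ of the corresponding weight by $\Lambda$. By Lemma \ref{llt} i), the convolution of two weights is the same, in the sense of $\doteq$, whichever of them receives this factor. This proves i) and ii).

In iii) we integrate $p'_{j-1}p_jp_j'$ with $z_{j-1}$, $h_j$ and $\omega_j$ fixed. For $\alpha_j$, integrate first over $z_j$ and the contents using Lemma \ref{llt} ii), and then sum over $(h_{j-1},\omega_{j-1})$ using \eqref{norm}. For $\lambda_j$, proceed in the same order using \eqref{pP}. For $\alpha_j^\sharp$, sum first over $(h_{j-1},\omega_{j-1})$ using \eqref{sumanchor}, and then integrate over $z_j$ using \eqref{match}. The three results are
\[
\doteq P_{m+\ell_j'}[B\,\varphi^*(\omega_j)](h_j-z_{j-1}),\qquad\text{with } B=\bar a,\ \Lambda,\ A\text{ respectively}.
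\]
They cancel because $A=\bar a-v\Lambda$.
\cvd

\subsection{The duality relation}

Let $f$ be a tame function of $\eta$. Let $g$ be a smooth function of the increments $u$, with bounded first and second derivatives, such that $g$ and $L'^*g$ are tame. With $\cE(f)=-\E_{\nu_N}[fLf]$, put
\[
[f]=\cE(f)^{1/2}+t^{-10},\qquad [g]=\cE'(g)^{1/2}+t^{-10}.
\]
We write $X\approx Y$ if $|X-Y|\le m^C[f][g]$. In particular, negligible errors are $\approx0$.

\begin{teor}[Approximate duality]\label{duality}
\begin{enumerate}
\item[i)] With the anchors held fixed,
\[
\E_\mu[g\,Lf]\approx\E_\mu[f\,L'^*g]+v\,\partial_\xi\E_\mu[fg].
\]
\item[ii)] If $\mu$ and $\hat\mu$ correspond to the same $\xi$ and to different anchors, then $\E_\mu[fg]\approx\E_{\hat\mu}[fg]$.
\end{enumerate}
\end{teor}
\pf
Let $\bar f_j$ be the $\nu_N$-conditional mean of $f$ given the configuration outside $\mathcal B_{j-3}\cup\dots\cup\mathcal B_{j+3}$ and the number of particles inside. Let $\bar g_j$ be the $\nu'$-conditional mean of $g$ obtained by integrating out $z_{j-3},\dots,z_{j+3}$. Both are tame. Seven blocks contain more than $m^2$ particles only with negligible probability. Hence (A3), and the Poincar\'e inequality for uniformly log-concave measures, give
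\begin{equation}\label{poinc}
\sum_j\E(f-\bar f_j)^2\le m^C[f]^2,\qquad \sum_j\E(g-\bar g_j)^2\le m^C[g]^2 .
\end{equation}
For moderate $\gamma_j$, the Cauchy--Schwarz inequality then yields
\begin{equation}\label{rule}
\sum_j\E\Big[|\gamma_j|\,|f-\bar f_j|\,\big(|g-\bar g_j|+|g-\bar g_{j-1}|\big)\Big]\approx0 .
\end{equation}
We reduce each of the three terms in i) to the form
\[
\Phi(\gamma)=\sum_j\E\big[(\gamma_{j+1}-\gamma_j)\,f\,\bar g_j\big]=\sum_j\E\big[\gamma_j\,f\,(\bar g_{j-1}-\bar g_j)\big].
\]

\smallskip\noindent\emph{The particle generator.}
Let $L^{(j)}=\sum_{o_j\le x<o_{j+1}}L_x$. Its transitions affect only the variables of anchor $j$, and its total jump rate $\Gamma_j$ is moderate. By the Cauchy--Schwarz inequality and \eqref{poinc},
\[
\sum_j\E_\mu\big|(g-\bar g_j)L^{(j)}f\big|\le\Big(\sum_j\E_\mu\big[\Gamma_j(g-\bar g_j)^2\big]\Big)^{1/2}\big(2\cE(f)\big)^{1/2}\approx0 .
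\]
The variables of anchor $j$ enter only the conditional laws of $z_j$ and $z_{j+1}$, on which $\bar g_j$ does not depend. So $\E_\mu[\bar g_j\mid\eta]$ is unchanged by the transitions of $L^{(j)}$, and
\[
\E_\mu[\bar g_jL^{(j)}f]=\E_\mu\big[\bar g_jf\,(L^{(j)})^*1\big]=\E_\mu\big[\bar g_jf\,(\alpha_{j+1}-\alpha_j)\big]
\]
by Lemma \ref{flux}. Therefore
\begin{equation}\label{T1}
\E_\mu[g\,Lf]\approx\Phi(\alpha).
\end{equation}

\smallskip\noindent\emph{The dual generator.}
Let $F(z)=\E_{\mu'}[f\mid z]$, which is a smooth function. Up to a negligible error, $\E_\mu[fL'^*g]$ equals $\sum_j\E_{\nu'}[gL_j'F]$. Only the conditional laws of anchors $j-1$ and $j$ depend on $z_j$. Let $\Sigma_j$ be the logarithmic derivative of their normalized weights with respect to $z_j$. It is moderate, and it has mean zero given $z$ and the other anchors. Hence
\[
\partial_{z_j}F=\E_{\mu'}[(f-\bar f_j)\Sigma_j\mid z],\qquad \sum_j\E_{\nu'}(\partial_{z_j}F)^2\le m^C[f]^2 .
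\]
Integrating the symmetric part of $L_j'$ by parts gives
\[
\E_{\nu'}[(g-\bar g_j)L_j'F]=-\frac K\sigma\,\E_{\nu'}[\partial_{z_j}g\,\partial_{z_j}F]+\E_{\nu'}\Big[(g-\bar g_j)\Big(\frac{G(w_{j-1},w_j)}{\sigma^2}-A_1\Big)\partial_{z_j}F\Big].
\]
The sum of these terms over $j$ is $\approx0$. By \eqref{dualflux}, the remaining terms are $\E_{\nu'}[\bar g_jL_j'F]=\E_{\mu'}[\bar g_jf(\alpha^\sharp_{j+1}-\alpha_j^\sharp)]$. Thus
\begin{equation}\label{T2}
\E_\mu[f\,L'^*g]\approx\Phi(\alpha^\sharp).
\end{equation}

\smallskip\noindent\emph{The motion of the frame.}
The logarithmic derivative in $\xi$ of the conditional density of $z_j$ is $\lambda_j-\lambda_j'$ minus its conditional mean. By Lemma \ref{centred} i) and a shift of the index,
\[
\partial_\xi\E_\mu[fg]\approx\sum_j\E[fg(\lambda_j-\lambda_j')]=\sum_j\E[fg(\lambda_{j+1}-\lambda_j')].
\]
In the $j$-th term insert the identity
\begin{equation}\label{split}
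fg=(f-\bar f_j)(g-\bar g_j)+\bar f_j(g-\bar g_j)+f\bar g_j .
\end{equation}
The first product is handled by \eqref{rule}, and the second by Lemma \ref{centred} ii). The third does not depend on $z_j$, so Lemma \ref{centred} i) allows us to replace $\lambda_j'$ by $\lambda_j$ there. We obtain
\begin{equation}\label{T3}
\partial_\xi\E_\mu[fg]\approx\Phi(\lambda).
\end{equation}

\smallskip\noindent\emph{Cancellation.}
Let $\gamma_j=\alpha_j-v\lambda_j-\alpha_j^\sharp$. By \eqref{rule} and the second expression for $\Phi$,
\[
\Phi(\gamma)\approx\sum_j\E\big[\gamma_j\,\bar f_j\,(\bar g_{j-1}-\bar g_j)\big].
\]
The factor multiplying $\gamma_j$ depends neither on $z_j$ nor on the variables of anchor $j-1$. The sum is therefore negligible by Lemma \ref{centred} iii). With \eqref{T1}, \eqref{T2} and \eqref{T3}, this proves i).

\smallskip\noindent\emph{Changing the anchors.}
Move the anchors one at a time, and use \eqref{split} when $x_j$ is moved. The functions $\bar f_j$ and $\bar g_j$ are the same before and after this move. The mean of $f\bar g_j$ under $\mu$ does not change, since only the conditional laws of $z_j$ and $z_{j+1}$ are modified. The mean of $\bar f_j(g-\bar g_j)$ under $\mu'$ does not change, since only the conditional law of the variables of anchor $j$ is modified.

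Up to a negligible error, the move thus changes $\E[fg]$ by at most
\[
2\,\|f-\bar f_j\|_{L^2(\nu_N)}\,\|g-\bar g_j\|_{L^2(\nu')}.
\]
The intervals defining the successive $\bar f_j$ still have bounded overlap, so \eqref{poinc} applies. Summing over $j$ proves ii).
\cvd

\subsection{Comparison of the variances}

\noindent{\bf Proof of Theorem \ref{main}. }
Let $e$ be $e_1$ or $e_2$, and write $\cV=\cV(e)$ and $\cV'=\cV'(e)$. For $0\le s\le t$ define
\[
f_s=\exp\big((t-s)L\big)H^y,\qquad g_s=\exp\big(sL'^*\big)H'.
\]
The function $f_s$ is tame because particles are conserved. The reversed diffusion also satisfies Lemma \ref{drift} i), so its flow is an $\ell^1$ contraction on increments, as in Step 1 of Theorem \ref{dualexp}. Hence $g_s$ and $L'^*g_s=\exp(sL'^*)L'^*H'$ are tame. The drift has bounded derivatives, so $g_s$ has the required regularity.

The function $f_0$ is the conditional mean of $H^y(\eta(t))$ given $\eta(0)$. The function $g_t$ is the conditional mean of $H'(z(0))$ given $z(t)$. The orthogonal decomposition of the two variances gives
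\begin{equation}\label{energy}
\begin{split}
\cV&=\|f_0-H^0\|_{L^2(\nu_N)}^2+2\int_0^t\cE(f_s)\,ds,\\
\cV'&=\|g_t-H'\|^2_{L^2(\nu')}+2\int_0^t\cE'(g_s)\,ds .
\end{split}
\end{equation}

Let $\mu_s$ be the measure $\mu$ with $\xi=vs$ and with the following anchors. Initially $x_j=jm+m/2$. Divide $[0,t]$ into intervals $[t_{k-1},t_k]$ of length between $1$ and $2$. In each interval choose a time at which $[f_s][g_s]$ does not exceed its average over the interval. At that time switch to the anchors $x_j=\lfloor vt_k\rfloor+jm+m/2$. These remain admissible until the next switch, and $\mu_t$ is the translate of $\mu_0$ by $y$.

Let $Q(s)=\E_{\mu_s}[f_sg_s]$. Theorem \ref{duality} i) bounds the derivative of $Q$ between switches, and Theorem \ref{duality} ii) bounds its jumps. By \eqref{energy},
\begin{equation}\label{Q}
|Q(t)-Q(0)|\le m^C\int_0^t[f_s][g_s]\,ds\le m^C(1+\cV)^{1/2}(1+\cV')^{1/2}.
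\end{equation}

We now evaluate the two end points. Under $\mu_0$, the difference $\Delta=H'-H^0$ is the sum over $j$ of
\[
\big(e((j-1)m)-e(jm)\big)\big(z_j-h_{j-1}-m\rho/2\big)-\sum_{x\in\mathcal B_j}\big(e(x)-e(jm)\big)(\eta_x-\rho).
\]
The mean of $\Delta$ is negligible, by translation invariance and telescoping. Terms whose indices are at distance at least $3$ have negligible covariance, by exponential mixing. Since $\sum_x(e(x+1)-e(x))^2\le1$, it follows that $\E\Delta^2\le m^C$.

Write
\[
Q(0)=\E_{\mu_0}[H^0H']+\E_{\nu_N}[(f_0-H^0)H^0]+\E_{\mu_0}[(f_0-H^0)\Delta].
\]
The middle term equals $-\cV/2$. By \eqref{energy}, the last term is at most $m^C\cV^{1/2}$ in absolute value. In the same way, using also Lemma \ref{TV},
\[
Q(t)=\E_{\mu_t}[H^yH']-\cV'/2+O\big(m^C(1+\cV')^{1/2}\big).
\]
Since $\E_{\mu_t}[H^yH']=\E_{\mu_0}[H^0H']$, inequality \eqref{Q} gives
\[
|\cV-\cV'|\le m^C(1+\cV)^{1/2}(1+\cV')^{1/2}.
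\]
The ratio $(1+\cV)/(1+\cV')$ therefore lies between $m^{-C}$ and $m^C$. Recall that $m$ is of order $(\log t)^{16}$. Theorem \ref{dualexp} and \eqref{moments} now give part i) for $e=e_1$ and part ii) for $e=e_2$.
\cvd

\end{document}
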